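\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem*{result}{Result}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Meromorphic hulls and approximation by Fatou--Bieberbach maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic embedding of the closed unit ball of $\C^2$ into $\C^2$ is constructed which is not a limit of injective entire maps. This disproves the approximation conjecture for univalent maps of the ball, and it shows that in dimension two a univalent map need not embed into a Loewner chain. The obstruction lies in the meromorphically convex hull of an embedded ball, which contains an open set that no entire curve avoiding the ball can enter. It is also proved that the complement of a compact strongly pseudoconvex domain in $\C^2$ need not be an Oka manifold, even when the domain is rationally convex.
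\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Anders\'en and Lempert~\cite{AnLe92}, an injective holomorphic map from the unit ball of $\C^n$, $n\ge 2$, into $\C^n$ is a limit of automorphisms exactly when its image is a Runge domain. Wermer~\cite{We59} had shown that the image need not be Runge, and Wold~\cite{Wo08} found that this can happen even for an injective \textit{entire} map. Limits of injective entire maps therefore form a larger class than limits of automorphisms. The \textit{approximation conjecture} asserts that this class contains every injective holomorphic map of the ball. Fiacchi~\cite{Fi17} relates it to two other conjectures: that such maps embed into Loewner chains (see also~\cite{ABW15}), and that their images are Runge in domains biholomorphic to $\C^n$.

The closest earlier result is due to Forn{\ae}ss and Wold~\cite{FoWo20}. They embedded the open ball into $\C^3$ so that its image is not Runge in any larger domain, and hence does not start a Loewner chain. That property depends on the boundary behavior of the map, and it never holds for a map which is injective near the closed ball. Their example thus leaves open the approximation conjecture, as well as the embedding problem in dimension two. For recent work in the positive direction, on non-Runge Fatou--Bieberbach domains and on the approximation of Runge embeddings, see~\cite{HKR26} and~\cite{GoPa26}.

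In this paper we show that all three conjectures fail in $\C^2$. In related work, Boudreaux and Shafikov~\cite{BoSh25} measure how one copy of $\C^2$ sits inside another using meromorphic hulls, or equivalently hulls with respect to hypersurfaces, in place of polynomial hulls. The maps of Wold and of Boc Thaler and Forstneri\v c~\cite{BTFo16} send balls to sets with large polynomial hulls but trivial meromorphic hulls, and this is used in~\cite{BoSh25} to produce meromorphic functions on the resulting long $\C^2$. Our counterexample, by contrast, is among the embedded balls whose meromorphic hull is not trivial. Every closed curve through such a hull meets the ball. We construct a ball for which the same is true of every \textit{entire} curve through an open part of the hull. An injective entire map, on the other hand, supplies many entire curves that pass close to the image of a ball and miss it.

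Section~\ref{s.hulls} introduces the hull with respect to entire curves, and Section~\ref{s.doubling} contains a length--area estimate by which points of this hull can be detected. The embedded ball is constructed in Section~\ref{s.ball}. The main result, Theorem~\ref{t.main}, is proved in Section~\ref{s.main}: there is a polynomial map, injective near the closed unit ball, which cannot be approximated even by maps that are injective on a certain ball of finite radius. The last section applies the same estimate to a question of Forstneri\v c on Oka complements.

The method is specific to dimension two, and we do not decide the approximation conjecture for $n\ge3$. We write $\B_r$ for the open ball of radius $r$ about the origin of $\C^2$ and $\D(a,r)$ for an open disc in $\C$, with $\B=\B_1$ and $\D_r=\D(0,r)$.

\section{Hulls with Respect to Curves}\label{s.hulls}

Let $K\subset\C^2$ be compact. As in~\cite{BoSh25}, the symbol $\widehat K$ denotes the \textit{meromorphically convex hull}, which consists of the points $w$ such that $|f(w)|\le\|f\|_K$ whenever $f$ is meromorphic on $\C^2$ and holomorphic near $K\cup\{w\}$. It agrees with the rationally convex hull, and also with the set of points $w$ such that every closed complex curve in $\C^2$ through $w$ meets $K$; see~\cite[Section~2]{BoSh25}. We modify the last description.

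\begin{definition}
An \textit{entire curve} is a nonconstant holomorphic map $f:\C\to\C^2$. The \textit{hull of $K$ with respect to entire curves} is
\[
e(K)=\{w\in\C^2:\ f(\C)\cap K\neq\varnothing\text{ for every entire curve $f$ with }w\in f(\C)\}.
\]
\end{definition}

Recall that a complex manifold $Y$ is \textit{Oka} if every holomorphic map into $Y$ from a neighborhood of a compact convex set in $\C^m$ is a uniform limit, on that set, of holomorphic maps $\C^m\to Y$. The next proposition explains our interest in $e(K)$.

\begin{prop}\label{p.basic}
Let $K\subset\C^2$ be compact.
\begin{enumerate}
\item[(i)] If $\Phi:\C^2\to\C^2$ is injective and holomorphic and $K\subset\Phi(\overline\B_r)$, then $e(K)\cap\Phi(\C^2)\subset\Phi(\overline\B_r)$.
\item[(ii)] If $\C^2\setminus K$ is Oka, then $e(K)\setminus K$ has no interior points.
\end{enumerate}
\end{prop}

\begin{proof}
(i) A point $z$ with $|z|>r$ lies on a complex line disjoint from $\overline\B_r$. The restriction of $\Phi$ to this line is an entire curve through $\Phi(z)$ that misses $K$.

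(ii) Let $U\subset\C^2\setminus K$ be a nonempty open set. Approximating a small linear disc in $U$, we obtain an entire curve that meets $U$ and misses $K$. Hence $U\not\subset e(K)$.
\end{proof}

\section{A Doubling Lemma}\label{s.doubling}

Fix two smooth paths $a_1,a_2:[0,1]\to\C$ that begin and end at $0$, and let $M=\max_{j,\theta}|a_j'(\theta)|$. The following definition describes a family of sheets of a holomorphic function which is carried into two disjoint parts of itself by continuation along $a_1$ and $a_2$.

\begin{definition}\label{d.doubled}
Let $T$ be holomorphic on $\D_R$, where $0<R\le\infty$. For $\delta>0$ set
\[
E_j=\{(\theta,\zeta)\in[0,1]\times\D_R:\ |T(\zeta)-a_j(\theta)|<\delta\},\qquad j=1,2.
\]
An open set $G\subset\D_R$ is \textit{doubled for $T$} if, for some $\delta$, there are relatively open and closed subsets $G_j\subset E_j$ whose slices $G_j(\theta)=\{\zeta:(\theta,\zeta)\in G_j\}$ satisfy
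\begin{equation}\label{e.doubled}
G_1(0)=G_2(0)=G,\qquad G_1(1)\cup G_2(1)\subset G,\qquad G_1(1)\cap G_2(1)=\varnothing.
\end{equation}
\end{definition}

\begin{lem}\label{l.doubling}
If $G$ is doubled for $T$, then
\[
\int_{G\cap\D_\rho}|T'|^2\,dA\le\frac{36\pi M^2}{\log(R/\rho)},\qquad 0<\rho<R.
\]
In particular, if $R=\infty$ and $G\neq\varnothing$, then $T$ is constant.
\end{lem}

The proof turns~\eqref{e.doubled} into a linear isoperimetric inequality and then applies the length--area method of Ahlfors~\cite{Ah35}.

\begin{proof}
Let $\chi:\C\to[0,1]$ be smooth, with compact support in $\D_\delta$. Define $u_j(\theta,\zeta)=\chi(T(\zeta)-a_j(\theta))$ on $G_j$, and $u_j=0$ elsewhere. The sets $G_j$ and $E_j\setminus G_j$ are open in $[0,1]\times\D_R$, and $\chi(T-a_j)$ vanishes near every point outside $E_j$. Thus $u_j$ coincides locally either with $0$ or with $\chi(T-a_j)$, and in particular it is smooth.

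Write $T=x+iy$ and $\omega=dx\wedge dy=|T'|^2dA$. For each $\theta$ consider the $1$-form
\[
\beta_{j,\theta}=u_j(\theta,\cdot)\,\big(\re a_j'(\theta)\,dy-\im a_j'(\theta)\,dx\big)
\]
on $\D_R$. The local description of $u_j$ and the chain rule give $d\beta_{j,\theta}=-(\partial u_j/\partial\theta)\,\omega$. Put
\[
\alpha=\sum_{j=1}^2\int_0^1(2+\theta)\beta_{j,\theta}\,d\theta,\qquad
W=\sum_{j=1}^2\int_0^1u_j(\theta,\cdot)\,d\theta .
\]
Then $0\le W\le2$ and $|\alpha|\le3MW|T'|$. Let $u$ be the function equal to $\chi(T)$ on $G$ and to $0$ elsewhere. By~\eqref{e.doubled} we have $u_1(0,\cdot)=u_2(0,\cdot)=u$ and $u_1(1,\cdot)+u_2(1,\cdot)\le u$. Integration by parts in $\theta$ now yields
\[
d\alpha=\Big(W+\sum_{j=1}^2\big(2u_j(0,\cdot)-3u_j(1,\cdot)\big)\Big)\omega\ \ge\ (W+u)\,\omega .
\]

Let $A(\rho)=\int_{\D_\rho}(W+u)\,\omega$. By Stokes' theorem and the Cauchy--Schwarz inequality,
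\[
A(\rho)^2\le\Big(3M\int_{\partial\D_\rho}W|T'|\,|d\zeta|\Big)^2
\le9M^2\cdot4\pi\rho\int_{\partial\D_\rho}W|T'|^2\,|d\zeta|\le36\pi M^2\rho\,A'(\rho).
\]
If $A(\rho)>0$, we integrate $A'/A^2$ from $\rho$ to $R$ and obtain $A(\rho)\le36\pi M^2/\log(R/\rho)$. This bound also holds if $A(\rho)=0$, and it does not depend on $\chi$. Since $T(G)\subset\D_\delta$, the lemma follows by letting $\chi$ increase to $1$ on $\D_\delta$.
\end{proof}

\section{An Embedded Ball That Is Not Meromorphically Convex}\label{s.ball}

Like Wermer's totally real disc with nontrivial hull (see~\cite{HoWe68,DuSi95}), our ball is invariant under the rotations $(w_1,w_2)\mapsto(e^{i\theta}w_1,e^{-i\theta}w_2)$ and meets some of the conics $\{w_1w_2=\mathrm{const}\}$ in several pieces. The pieces will be arranged as the three sheets of the cubic
\[
p(s)=s^3-3s .
\]
Let $S$ be the strip $\{|\im s|<1\}$ with the set $Z=\{x+iy:\ 3x^2-y^2=3,\ y\le0\}$ removed. Thus $S$ is obtained by cutting the strip from the critical points $\pm1$ of $p$ down to its lower edge. It is simply connected and invariant under $s\mapsto-\bar s$, and $p'\neq0$ on $S$. Also, $-3$ is the only zero in $S$ of
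\begin{equation}\label{e.factor}
p(s)+18=(s+3)(s^2-3s+6).
\end{equation}

\begin{lem}\label{l.cubic}
The following hold.
\begin{enumerate}
\item[(i)] If $s,s'\in S$ and $s^2+ss'+s'^2=3$, then $\re s\neq\re s'$, and neither point equals $-3$.
\item[(ii)] There are smooth paths $s_j^\pm:[0,1]\to S\setminus\{-3\}$, $j=1,2$, with $p\circ s_j^-=p\circ s_j^+$, such that $(s_1^-,s_1^+)$ joins $(-\sqrt3,\sqrt3)$ to $(0,\sqrt3)$, and $(s_2^-,s_2^+)$ joins $(-\sqrt3,\sqrt3)$ to $(-\sqrt3,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $s=x+iy$ and $s'=x+iy'$ the equation reads
\[
3x^2-(y^2+yy'+y'^2)+3ix(y+y')=3 .
\]
The real part shows that $x\ne0$. Hence $y'=-y$ and $3x^2-y^2=3$, so one of the two points lies in $Z$, which is excluded. If $s=-3$, then $s'=(3\pm i\sqrt{15})/2\notin S$.

(ii) Let $s_1^-$ run from $-\sqrt3$ to $0$ along the real axis, passing above $-1$ on a small half-circle. We parametrize it smoothly by pausing at the corners. Then $p\circ s_1^-$ is a loop based at $0$, and it lies in as small a neighborhood of $[0,2]$ as we wish. Since $p$ maps $[\sqrt3,2]$ onto $[0,2]$ with $p'>0$, it has a holomorphic inverse near $[0,2]$, with values in $S\setminus\{-3\}$, that sends $0$ to $\sqrt3$. Applying this inverse to $p\circ s_1^-$ gives $s_1^+$. Finally, set $s_2^-=-\overline{s_1^+}$ and $s_2^+=-\overline{s_1^-}$, and note that $p(-\bar s)=-\overline{p(s)}$.
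\end{proof}

In this section and the next, Lemma~\ref{l.doubling} is applied with the loops $a_j=p\circ s_j^\pm$.

Choose a simply connected domain $\Delta\subset\subset S$ that contains $-3$ and the four paths $s_j^\pm$. Let $\sigma:\D_{1/2}\to\Delta$ be a conformal bijection with $\sigma(0)=-3$. By~\eqref{e.factor}, the function $q(\tau)=(p(\sigma(\tau))+18)/\tau$ is holomorphic and zero-free on $\D_{1/2}$. We have $p(s)-p(s')=(s-s')(s^2+ss'+s'^2-3)$, and the second factor has a compact zero set in $\overline\Delta\times\overline\Delta$. Lemma~\ref{l.cubic}(i) therefore gives a constant $c>0$ such that
\begin{equation}\label{e.gap}
\tau\ne\tau',\ \ p(\sigma(\tau))=p(\sigma(\tau'))\quad\Longrightarrow\quad
|\re\sigma(\tau)-\re\sigma(\tau')|\ge c,\ \ |\tau|\ge c,\ \ |\tau'|\ge c .
\end{equation}
Fix $\lambda>0$ with $ce^{\lambda c}>1$. Since $|z_1z_2|<1/2$ on $\B$, we may define $\psi:\B\to\C^2$ by
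\begin{equation}\label{e.psi}
\psi(z)=\big(z_1e^{\lambda\sigma(\tau)},\ z_2e^{-\lambda\sigma(\tau)}q(\tau)\big),\qquad\tau=z_1z_2 .
\end{equation}
With the notation $t(w)=w_1w_2-18$, this map satisfies
\begin{equation}\label{e.t}
t(\psi(z))=p(\sigma(z_1z_2)).
\end{equation}

\begin{prop}\label{p.inj}
The map $\psi$ is injective. Moreover, if $t(\psi(z))=t(\psi(z'))$ and $\re\sigma(z_1z_2)<\re\sigma(z_1'z_2')$, then $|\psi_1(z)|<|\psi_1(z')|$.
\end{prop}

\begin{proof}
Write $\tau=z_1z_2$ and $\tau'=z_1'z_2'$. Under the hypotheses of the second assertion, \eqref{e.gap} and~\eqref{e.t} give $|z_1'|\ge|\tau'|\ge c$ and
\[
|\psi_1(z')|\ge ce^{\lambda c}e^{\lambda\re\sigma(\tau)}>e^{\lambda\re\sigma(\tau)}>|\psi_1(z)| .
\]
Now suppose that $\psi(z)=\psi(z')$. By what was just proved, $\re\sigma(\tau)=\re\sigma(\tau')$, so $\tau=\tau'$ by~\eqref{e.gap}. Since $q$ has no zeros, \eqref{e.psi} shows that $z=z'$.
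\end{proof}

For $s=\sigma(\tau)\in\Delta\setminus\{-3\}$ put $m(s)=|\tau|^{1/2}e^{\lambda\re s}$. The circle $\{z_1z_2=\tau,\ |z_1|=|z_2|\}$ lies on the sphere $|z|^2=2|\tau|$, and $\psi$ maps it onto the circle
\[
C_s=\{w\in\C^2:\ t(w)=p(s),\ |w_1|=m(s)\}.
\]

Since $p$ is locally biholomorphic on $\Delta$, there are $\delta>0$ and a compact set $\Gamma\subset\Delta\setminus\{-3\}$ with the following property. For all $j$ and $\theta$, the branches $s^\pm_{j,\theta}$ of $p^{-1}$ that send $a_j(\theta)$ to $s_j^\pm(\theta)$ are defined on $\D(a_j(\theta),\delta)$ and take values in $\Gamma$. Their values depend continuously on $\theta$ and on the point of the disc. Choose $r<1$ such that $2|\sigma^{-1}(s)|\le r^2$ on $\Gamma$, and set
\begin{equation}\label{e.K}
K=\psi(\overline\B_r).
\end{equation}
Then $C_s\subset K$ for every $s\in\Gamma$.

Let $b_1,b_2,b_3$ be the branches of $p^{-1}$ on $\D_\delta$ that send $0$ to $-\sqrt3$, $0$, $\sqrt3$, respectively. After decreasing $\delta$ we have $\re b_1<\re b_2<\re b_3$. By Proposition~\ref{p.inj}, the functions $m_i=m\circ b_i$ then satisfy
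\begin{equation}\label{e.order}
m_1<m_2<m_3\quad\text{on }\D_\delta .
\end{equation}
The open set that concerns us is
\[
P=\{w\in\C^2:\ |t(w)|<\delta,\ \ m_1(t(w))<|w_1|<m_3(t(w))\}.
\]
It is a union of holomorphic annuli, the level sets of $t$, whose boundaries lie in $K$.

\begin{prop}\label{p.pocket}
The sets $K$ and $P$ have the following properties.
\begin{enumerate}
\item[(i)] For every $r'\in(r,1)$ there is a point $z$ with $|z|=r'$, $z_1z_2\ne0$ and $\psi(z)\in P$. In particular, $P\setminus K\neq\varnothing$.
\item[(ii)] $P\subset\widehat K$.
\item[(iii)] If $f:\D_R\to\C^2\setminus K$ is holomorphic, then $f^{-1}(P)$ is doubled for $t\circ f$.
\item[(iv)] $P\subset e(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $A=\{t=0,\ m_1(0)\le|w_1|\le m_3(0)\}$. Suppose that $A\subset\psi(\B)$. By~\eqref{e.t}, the continuous function $\sigma(z_1z_2)$ would map the connected set $\psi^{-1}(A)$ into the finite set $p^{-1}(0)$, while taking both values $\pm\sqrt3$. Hence $A\not\subset\psi(\B)$. As $A$ is connected and meets $K$, it contains a point $\psi(z)$ with $|z|=r'$. This point is not in $K$, so it is not on the boundary circles of $A$, and therefore it lies in $P$. Also $z_1z_2\ne0$, because $p(\sigma(0))\ne0$.

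(ii) A closed curve disjoint from $K$ is the zero set of an entire function $F$. Since $K$ is contractible, $F$ has a continuous logarithm on $K$, and so its winding number along each circle $C_s$, $s\in\Gamma$, is zero. By the argument principle, $F$ has no zeros on the annuli that make up $P$.

(iii) Let $T=t\circ f$, and let $E_j$ be as in Definition~\ref{d.doubled}. The functions
\[
h_j^\pm(\theta,\zeta)=|f_1(\zeta)|-m\big(s_{j,\theta}^\pm(T(\zeta))\big)
\]
are continuous on $E_j$. They have no zeros, because $f$ misses $C_s$ for $s\in\Gamma$. Hence $G_j=\{h_j^->0>h_j^+\}$ is open and closed in $E_j$. By Lemma~\ref{l.cubic}(ii), $G_1(0)=G_2(0)=f^{-1}(P)$, while
\begin{align*}
G_1(1)&=\{|T|<\delta,\ \ m_2(T)<|f_1|<m_3(T)\},\\
G_2(1)&=\{|T|<\delta,\ \ m_1(T)<|f_1|<m_2(T)\}.
\end{align*}
By~\eqref{e.order}, these are disjoint subsets of $f^{-1}(P)$.

(iv) Suppose that a holomorphic map $f:\C\to\C^2\setminus K$ meets $P$. By (iii) and Lemma~\ref{l.doubling}, $t\circ f$ is a constant $t_0\in\D_\delta$. The function $|f_1|$ omits $m_1(t_0)$ and $m_3(t_0)$ and takes a value between them, so it stays between them. Thus $f_1$ is a nonzero constant, and $f_2=(t_0+18)/f_1$ is constant as well.
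\end{proof}

\noindent\textbf{Remark.} Property (iii) also explains (ii). A closed curve that misses $K$ has a finite number $N$ of sheets in $P$, and continuation along $a_1$ and $a_2$ shows that $N\ge2N$. An entire curve may have infinitely many sheets, and Lemma~\ref{l.doubling} replaces this count.

\section{A Counterexample to the Approximation Conjecture}\label{s.main}

We now combine Proposition~\ref{p.pocket} with the argument of Proposition~\ref{p.basic}(i).

\begin{thm}\label{t.main}
There exist a polynomial map $\varphi:\C^2\to\C^2$ that is injective on a neighborhood of $\overline\B$, and numbers $\varepsilon>0$ and $0<\kappa<1<R$, such that no holomorphic map $\Phi:\B_R\to\C^2$ with
\[
\sup_{\B_\kappa}|\Phi-\varphi|<\varepsilon
\]
is injective. In particular, $\varphi|_\B$ is not a locally uniform limit of injective holomorphic maps $\C^2\to\C^2$.
\end{thm}

\begin{proof}
Let $\psi$, $r$, $K$ and $P$ be as in Section~\ref{s.ball}, and fix $r<r_1<r_2<r_3<r_4<1$. We claim that there is no sequence of injective holomorphic maps $\Phi_k:\B_{R_k}\to\C^2$, with $R_k\to\infty$, that converges to $\psi$ uniformly on $\B_{r_3}$.

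Suppose that there is one. The compact sets $K$ and $\psi(\partial\B_{r_1})$ are disjoint, and for large $k$ their distance exceeds $|\Phi_k-\psi|$ on $\partial\B_{r_1}$. Rouch\'e's theorem then gives
\begin{equation}\label{e.rouche}
K\subset\Phi_k(\B_{r_1}).
\end{equation}
By Proposition~\ref{p.pocket}(i) there is a point $z$ with $|z|=r_2$, $z_1z_2\ne0$ and $\psi(z)\in P$. The line
\[
\ell(\zeta)=(z_1+\zeta\bar z_2,\ z_2-\zeta\bar z_1)
\]
satisfies $|\ell(\zeta)|^2=r_2^2(1+|\zeta|^2)$, so it misses $\B_{r_1}$. The map $f_k=\Phi_k\circ\ell$ is defined on $\D_{R_k-1}$, and it misses $K$ by~\eqref{e.rouche} and the injectivity of $\Phi_k$.

Choose $\rho>0$ so small that $\ell(\overline\D_\rho)\subset\B_{r_3}$ and $\psi(\ell(\overline\D_\rho))\subset P$. Then $\D_\rho\subset f_k^{-1}(P)$ for large $k$. By Proposition~\ref{p.pocket}(iii) and Lemma~\ref{l.doubling},
\[
\int_{\D_\rho}|(t\circ f_k)'|^2\,dA\le\frac{36\pi M^2}{\log((R_k-1)/\rho)}\longrightarrow0 .
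\]
Consequently the limit $t\circ\psi\circ\ell=p(\sigma(\ell_1\ell_2))$ of the functions $t\circ f_k$ is constant on $\D_\rho$. This is impossible, since $p\circ\sigma$ is nonconstant and $\ell_1\ell_2$ is a quadratic polynomial with leading coefficient $-\bar z_1\bar z_2\ne0$. The claim follows.

Let $\varphi_0(z)=\psi(r_4z)$ and $\kappa=r_3/r_4$. By the claim, there are $\varepsilon>0$ and $R>1$ such that no injective holomorphic map on $\B_R$ is within $2\varepsilon$ of $\varphi_0$ on $\B_\kappa$. The map $\varphi_0$ is injective on $\B_{1/r_4}$. Hence its Taylor polynomial $\varphi$ of sufficiently high degree is injective near $\overline\B$ and is within $\varepsilon$ of $\varphi_0$ on $\B$. This polynomial has the required property.
\end{proof}

Composing with an affine map, we may assume that $\varphi(0)=0$ and $d\varphi(0)=I$. A \textit{normalized Loewner chain} is a family of injective holomorphic maps $g_\eta:\B\to\C^2$, $\eta\ge0$, with increasing images, $g_\eta(0)=0$ and $dg_\eta(0)=e^\eta I$. To deal with the other two conjectures we use two known facts.

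\begin{result}[{\cite[Theorem 2.1]{AnLe92}}]
An injective holomorphic map $\B\to\C^2$ with Runge image is a locally uniform limit of automorphisms of $\C^2$.
\end{result}

\begin{result}[{see \cite[Chapter 8]{GrKo03} and \cite{ABW13,ABW15}}]
If $(g_\eta)$ is a normalized Loewner chain, then $\bigcup_\eta g_\eta(\B)$ is biholomorphic to $\C^2$, and $g_0(\B)$ is Runge in it.
\end{result}

\begin{cor}\label{c.loewner}
Let $\varphi$ be the normalized map of Theorem~\ref{t.main}.
\begin{enumerate}
\item[(i)] $\varphi(\B)$ is not Runge in any domain $\Omega\subset\C^2$ that contains it and is biholomorphic to $\C^2$.
\item[(ii)] There is no normalized Loewner chain with $g_0=\varphi|_\B$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Suppose that $\varphi(\B)$ is Runge in $\Omega$, and let $\Phi:\C^2\to\Omega$ be biholomorphic. Then $\Phi^{-1}\circ\varphi|_\B$ has Runge image, so it is a limit of automorphisms $\alpha_k$. The injective entire maps $\Phi\circ\alpha_k$ converge to $\varphi$ on $\B$, contrary to Theorem~\ref{t.main}.

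(ii) This follows from (i) and the second result above.
\end{proof}

\noindent\textbf{Remark.} The conclusion of Theorem~\ref{t.main} is stable under small perturbations of $\varphi$ on $\B_\kappa$. Hence the maps that embed into normalized Loewner chains are not even dense among the normalized univalent maps of $\B$. We do not know whether every limit of injective entire maps that is injective on $\B$ sends the smaller closed balls to meromorphically convex sets.

\section{Further results}\label{s.further}

Kusakabe~\cite{Ku24} proved that the complement of a compact polynomially convex set in $\C^n$, $n\ge2$, is Oka, and further Oka complements are constructed in~\cite{DGWX26}. Forstneri\v c~\cite{Fo23} asked whether the complement of a compact strongly pseudoconvex domain is always Oka. In $\C^2$ the answer is negative, and it remains so for meromorphically convex domains. Polynomial convexity in Kusakabe's theorem therefore cannot be weakened to rational convexity.

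\begin{thm}\label{t.oka}
Each of the following sets is the closure of a smoothly bounded strongly pseudoconvex domain in $\C^2$, and its complement is not Oka:
\begin{enumerate}
\item[(i)] the embedded closed ball $K$ defined in~\eqref{e.K};
\item[(ii)] the set
\[
L=\big\{w\in\C^2:\ F(w)\neq0,\ \ |w|^2+|F(w)|^{-2}\le\Lambda^2\big\},\qquad F(w)=w_2(w_1^2-1)-1,
\]
for every sufficiently large $\Lambda$.
\end{enumerate}
Moreover, $\widehat L=L$.
\end{thm}

\begin{proof}
(i) The map $\psi$ is biholomorphic near $\overline\B_r$. By Proposition~\ref{p.pocket}, $P\setminus K$ is a nonempty open subset of $e(K)\setminus K$, so Proposition~\ref{p.basic}(ii) applies.

(ii) The map $J(w)=(w,1/F(w))$ properly embeds the connected manifold $X=\{F\ne0\}$ into $\C^3$. Thus $|J|^2$ is a strictly plurisubharmonic exhaustion function on $X$. Being a real rational function, it has finitely many critical values. Let $\Lambda\ge8$ be such that $\Lambda^2$ exceeds all of them. Then $L=\{|J|\le\Lambda\}$ has smooth strongly pseudoconvex boundary, and it is connected because it is a deformation retract of $X$. The curve $\{F=0\}$ misses $L$, and hence misses $\widehat L$. If $w^0\in X\setminus L$, then the rational function $g=\langle J,J(w^0)\rangle$ satisfies $\|g\|_L\le\Lambda|J(w^0)|<|g(w^0)|$. This proves that $\widehat L=L$.

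The open set $U=\{w\in\B_7\setminus L:\ |w_1|<1/2\}$ contains $(0,-1)$. By Proposition~\ref{p.basic}(ii), it suffices to show that a holomorphic map $f:\C\to\C^2\setminus L$ with $f(\zeta_0)\in U$ for some $\zeta_0$ is constant. We apply Lemma~\ref{l.doubling} with
\[
T=f_1,\qquad a_1(\theta)=1-e^{2\pi i\theta},\qquad a_2=-a_1,\qquad\delta=1/2 .
\]

Let $\Omega$ be the component of $f^{-1}(\B_7)$ that contains $\zeta_0$. It is simply connected by the maximum principle, and $|f|=7$ on $\partial\Omega$. Since $f$ misses $L$ and $\Lambda^2-49>4$, we have
\begin{equation}\label{e.tube}
|f_2\,(T^2-1)-1|<1/2\quad\text{on }\overline\Omega .
\end{equation}
Suppose that $\zeta\in\overline\Omega$ and $(\theta,\zeta)\in E_j$. Then $|T(\zeta)|<5/2$ and $|T(\zeta)\pm1|>1/2$, so $|f_2(\zeta)|<6$ by~\eqref{e.tube}, and therefore $|f(\zeta)|<7$. This shows that
\begin{equation}\label{e.noboundary}
E_j\cap([0,1]\times\partial\Omega)=\varnothing,\qquad j=1,2 .
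\end{equation}

By~\eqref{e.tube}, $T$ omits $\pm1$ on $\Omega$. Hence $T|_\Omega$ lifts to a map $\widetilde T:\Omega\to Y$, where $\pi:Y\to\C\setminus\{\pm1\}$ is the universal covering. Let $o\in\pi^{-1}(0)$ lie in the same sheet over $\D_{1/2}$ as $\widetilde T(\zeta_0)$. The fundamental group $H$ of $\C\setminus\{\pm1\}$ at $0$ is free on $a_1$ and $a_2$, and we identify it with $\pi^{-1}(0)$ by lifting loops from $o$. For $\gamma\in H$, the lift of $a_j$ that starts at $\gamma$ ends at $\gamma a_j$. Let $V_{j,\gamma}(\theta)$ be the sheet over $\D(a_j(\theta),1/2)$ that contains the point of this lift at time $\theta$. The sets
\[
V_{j,\gamma}=\{(\theta,y)\in[0,1]\times Y:\ y\in V_{j,\gamma}(\theta)\},\qquad\gamma\in H,
\]
are open, and they partition $\{(\theta,y):|\pi(y)-a_j(\theta)|<1/2\}$.

Let $H^+\subset H$ consist of the words in $a_1,a_2$ without inverses, including the empty word. Define
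\[
G_j=\big\{(\theta,\zeta)\in[0,1]\times\Omega:\ (\theta,\widetilde T(\zeta))\in V_{j,\gamma}\text{ for some }\gamma\in H^+\big\}.
\]
This set is open and closed in $E_j\cap([0,1]\times\Omega)$, and hence in $E_j$ by~\eqref{e.noboundary}. Both slices $G_j(0)$ equal the preimage $G$ under $\widetilde T$ of the sheets over $\D_{1/2}$ labeled by $H^+$. The slice $G_j(1)$ is the preimage of the sheets labeled by $H^+a_j$. Since $H^+a_1$ and $H^+a_2$ are disjoint subsets of $H^+$, the set $G$ is doubled for $T$. It contains $\zeta_0$, so $T$ is constant by Lemma~\ref{l.doubling}.

The constant value of $T$ lies in $\D_{1/2}$. Thus~\eqref{e.noboundary} implies that $\partial\Omega=\varnothing$, that is, $\Omega=\C$. The map $f$ is then bounded, and hence constant.
\end{proof}

\end{document}
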